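\documentclass[conference,onecolumn]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools}
\usepackage[bookmarks]{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{lem}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title{Distillable Key Is Discontinuous}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the distillable key of bipartite quantum states and the two-way secret-key capacity of quantum channels are discontinuous in fixed finite dimension, and that neither has a strong converse. The cause is a family of bound entangled states for which one ebit, shared among all copies, raises the key rate per copy by an arbitrarily large amount.
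\end{abstract}

\section{Introduction}

The continuity of conditional entropy is now well understood. Alhejji and Smith \cite{AS20} found the tight classical bound, and Berta \emph{et al.} \cite{BCKLZ26} found the tight form of the quantum bound of Alicki, Fannes and Winter \cite{AF04,W16}. A principal use of such bounds is to show that communication rates are continuous. Leung and Smith \cite{LS09} did this for the unassisted capacities of quantum channels, and left open the case of two-way assistance. Schmitt and Sutter \cite{SS26} recently proved that distillable entanglement is continuous. Singh and Wilde \cite{SW26} then proved that the two-way quantum capacity is continuous, and that the two-way secret-key capacity is continuous wherever the former is positive. They also showed that continuity of the secret-key capacity at all channels is equivalent to continuity of distillable key at all states (see also \cite{DBH26}). In this paper, we settle this remaining question in the negative.

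All systems are finite dimensional and logarithms are binary. In a key protocol, Alice and Bob share $\rho^{\otimes n}$ and Eve holds a purifying system $E$. Alice and Bob perform finitely many rounds of local operations and classical communication (LOCC), whose transcript $F$ is public, and output $K_A,K_B\in\cK$. The protocol has error at most $\epsilon$ if the final state of $K_AK_BFE$ is within trace distance $\epsilon$ of a state of the form
\begin{align}
\frac{1}{|\cK|}\sum_{\kappa\in\cK}\proj{\kappa,\kappa}\otimes\omega_{FE}.
\end{align}
The distillable key $K_D(\rho)$ is the supremum of the rates $\frac1n\log|\cK|$ attainable with vanishing error \cite{DW05,HHHO09}. The two-way secret-key capacity $P_{\leftrightarrow}(\cN)$ is defined in the same way, with $n$ adaptive uses of a channel $\cN$ whose environment goes to Eve. We write $\Gamma$ for transposition of Alice's systems and call an operator $M$ PPT if $M\geq0$ and $M^\Gamma\geq0$. An ebit is the state $\ket\Phi=(\ket{00}+\ket{11})/\sqrt2$. No ebits can be distilled from a PPT state, although key sometimes can \cite{HHHO05}.

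The question matters because a state is only ever known approximately, and a discontinuous rate cannot be estimated from an approximation, however good. It is also tied to two other questions. One is whether there is a strong converse, meaning that the error tends to one at all rates above capacity. This was recently proved for unassisted private communication \cite{CHT26,BT26}. The other is whether a catalyst can improve an asymptotic rate. For the distillation of ebits it cannot, if the state is distillable \cite{GKS23} or PPT \cite{LRS23}.\\

\noindent\textit{Main Result:}
Let $q$ be a sufficiently large prime and let $L=\log q$. There is a PPT state $\rho$ with the following properties.
\begin{itemize}
\item[(a)] $K_D(\rho)\leq 3L-L/30000$.
\item[(b)] From $\rho^{\otimes n}$ and a single ebit, key can be distilled at rate $3L-2\sqrt L$ with vanishing error. The ebit is returned at the end, also with vanishing error.
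\end{itemize}
Consequently, $K_D$ is discontinuous in trace distance and $P_\leftrightarrow$ is discontinuous in diamond distance, each in a fixed finite dimension. The jump is at least $L/30000-2\sqrt L$, which can be made arbitrarily large. Moreover, both quantities can be exceeded by this amount with error at most $1/\sqrt2+o(1)$, so neither has a strong converse.\\

The idea is as follows. Each copy of $\rho$ contains a shared secret $p$, and a second secret that Bob can read only if he learns a string $x$ held by Alice. Eve already knows $x+zp$ for some $z\in\{1,\dots,6\}$. Announcing $x+zp$ therefore costs nothing, whereas announcing $x+z'p$ with $z'\neq z$ gives away $p$. The value of $z$ is stored in a small register. Alice and Bob can read that register with the help of an ebit, which survives and is passed to the next copy. Without the ebit they misread it with constant probability. Most of the work goes into showing that every nearly optimal protocol does read $z$.

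Several ingredients have precedents. Discrimination of states with a returned ebit was found by Yu, Duan and Ying \cite{YDY12}. Our example, whose average state is separable, is modeled on the factorizable Schur multipliers of Haagerup and Musat \cite{HM11}. Twisting by a shield is from \cite{HHHO05}, and the shield we use is from \cite{HPHH08}. Bounding a protocol by its action on the partial transpose is an idea from \cite{BCHW15}.

\section{Proof}

We write $\pi$ for the maximally mixed state of any system. For Hermitian operators, $\pm X\leq Y$ means $-Y\leq X\leq Y$. If $\pm X\leq Y$ and $\pm X'\leq Y'$, then $\pm X\otimes X'\leq Y\otimes Y'$. All $O(\cdot)$ terms have absolute constants. The first three steps construct $\rho$, the fourth proves (b), the next three prove (a), and the last derives the consequences.

\subsection{Erasing}

Let $c_1,c_2,c_3$ be the standard basis of $\mathbb R^3$, and let $c_4,c_5,c_6$ be the vectors $(c_a+c_b)/\sqrt2$ with $a<b\leq3$. Give Alice a qutrit $C_A$ and Bob a six-dimensional register $C_B$. With $\zeta=e^{2\pi\mathrm i/6}$, define the orthonormal vectors
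\begin{align}
\ket{\psi_z}=\frac1{\sqrt6}\sum_{i=1}^6\zeta^{iz}\ket{c_i}\ket i,\qquad z\in\{1,\dots,6\}.
\end{align}
Their average $\bar\psi=\frac16\sum_z\psi_z=\frac16\sum_i\proj{c_i}\otimes\proj i$ is separable.

\begin{lem}\label{lem:erase}
(i) On the span of the $\ket{\psi_z}$, the measurement $\{\psi_z\}$ can be performed by LOCC with one ebit, which is returned exactly. Besides $z$, the transcript contains only two uniform bits that are independent of everything else.

(ii) Every measurement $\{M_z\}$ with PPT elements satisfies $\frac16\sum_z\tr M_z\psi_z\leq1-\frac1{2600}$.
\end{lem}

\begin{proof}
(i) Alice maps her qutrit into two qubits by the isometry $\ket c\mapsto(c\cdot\vec\sigma\otimes I)\ket\Phi$, where $\vec\sigma$ are the Pauli matrices. She teleports the second qubit to Bob. The vector $\ket{c_i}\ket i$ has now become $(I\otimes(c_i\cdot\vec\sigma)^T)\ket\Phi\ket i$. Controlled on $i$, Bob applies the unitary $(c_i\cdot\vec\sigma)^T$, whose square is $I$. This leaves $\ket\Phi\ket i$. By linearity, $\ket{\psi_z}$ becomes $\ket\Phi\otimes6^{-1/2}\sum_i\zeta^{iz}\ket i$, and Bob measures in the Fourier basis.

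(ii) Let $Z=\sum_i\zeta^i\proj i$ act on $C_B$, and write
\[
\sum_zZ^{-z}M_zZ^z=\sum_{i,j}N_{ij}\otimes\ket i\bra j .
\]
This operator is PPT, and $N_{ii}=I$ because $\sum_zM_z=I$. Its transpose on Bob's side is positive, so $N_{ij}=U_j^\dagger U_i$ for some isometries $U_i$ from $\mathbb C^3$ into a common space. Put $\delta_{ij}=U_ic_j-U_jc_i$. The probability of success is
\begin{align}
\frac1{36}\sum_{i,j}\bra{c_i}N_{ij}\ket{c_j}=\frac1{36}\sum_{i,j}\operatorname{Re}\langle U_jc_i,U_ic_j\rangle=1-\frac1{36}\sum_{i<j}\|\delta_{ij}\|^2 .
\end{align}
Among any three unit vectors, two are within distance $\sqrt3$. By symmetry, we may assume that $\|U_1c_1-U_2c_2\|\leq\sqrt3$ and $c_4=(c_1+c_2)/\sqrt2$. Then
\[
\sqrt2\,U_4(c_1-c_2)=(U_1c_1-U_2c_2)+\delta_{12}+\sqrt2\,(\delta_{41}-\delta_{42}).
\]
The left side has norm $2$. The Cauchy--Schwarz inequality gives $\sum_{i<j}\|\delta_{ij}\|^2\geq(2-\sqrt3)^2/5>36/2600$.
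\end{proof}

\subsection{Hiding}

Let $\cV=\mathbb Z_q^2$. Call an operator \emph{$\delta$-small} if it is a finite sum $\sum_\xi\lambda_\xi\omega_\xi$, where $\lambda_\xi\geq0$, $\sum_\xi\lambda_\xi^{3/4}\leq\delta$, and each $\omega_\xi$ is a product state between Alice and Bob that is diagonal in the standard basis. Such an operator is invariant under $\Gamma$, and has trace at most $\delta$ when $\delta\leq1$. If $J$ is $\delta$-small, then so is $\pi\otimes J$, and $\Pi\otimes J$ is $(\delta\tr\Pi)$-small for every diagonal projector $\Pi$. Under sums, the parameters $\delta$ add.

Consider a bipartite system in which each party has a distinguished register with basis $\cV$. Let $\Pi_a$ project onto both of these registers having the value $a$, and let $\Pi_{\neq}=I-\sum_a\Pi_a$. For a state $\tau$ with $\Pi_{\neq}\tau=0$, put $\tau_{ab}=\Pi_a\tau\Pi_b$ and $\bar\tau=\sum_a\tau_{aa}$.

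\begin{lem}\label{lem:hide}
For every $\delta>0$ there are a bipartite system $S$, unitaries $(V_a)_{a\in\cV}$ on $S$ and a $\delta$-small operator $J$ on $S$ with the following property. Let $\nu=\tr(\Pi_{\neq}\otimes J)$. For every $\tau$ as above, the state
\begin{align}
\cH(\tau)=\frac1{1+\nu}\Big(\sum_{a,b}\tau_{ab}\otimes V_a\pi V_b^\dagger+\Pi_{\neq}\otimes J\Big)
\end{align}
satisfies
\begin{align}\label{eq:hide}
(1+\nu)\,\cH(\tau)^\Gamma=\bar\tau^\Gamma\otimes\pi+J',\qquad 0\leq J'\leq2\,\Pi_{\neq}\otimes J .
\end{align}
In particular, $\cH(\tau)$ is PPT whenever $\bar\tau$ is.
\end{lem}

\begin{proof}
Let $d$ be a power of two, and index a basis of $\mathbb C^d$ by bit strings. The operator $V=\sum_{i,j}(-1)^{i\cdot j}\ket{i,j}\bra{j,i}$ is Hermitian and unitary. Its partial transpose is $\sqrt d$ times a Hadamard unitary on the span of the $\ket{i,i}$, so $\pm V^\Gamma\leq\sqrt d\sum_i\proj{i,i}$.

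Let $S$ consist of one pair $\mathbb C^d\otimes\mathbb C^d$ for each $a\in\cV$, and let $V_a$ act as $V$ on pair $a$. For $a\neq b$, we have $V_a\pi V_b^\dagger=V_b\pi V_a^\dagger$ and
\[
\pm(V_a\pi V_b^\dagger)^\Gamma\leq J_{ab}:=d^{-3}\sum_{i,j}\proj{i,i}_a\otimes\proj{j,j}_b\otimes\pi .
\]
Each $J_{ab}$ is $d^{-1/4}$-small. Their sum $J$ over unordered pairs is therefore $\delta$-small for large $d$.

The Hermitian operator $(\tau_{ab}+\tau_{ba})^\Gamma$ is supported where the two registers read $(a,b)$ or $(b,a)$. Its Hilbert--Schmidt norm is at most one, so $\pm(\tau_{ab}+\tau_{ba})^\Gamma\leq\Pi_{\neq}$. Hence the terms with $a\neq b$ contribute to $(1+\nu)\cH(\tau)^\Gamma$ an operator between $-\Pi_{\neq}\otimes J$ and $\Pi_{\neq}\otimes J$. This proves \eqref{eq:hide}.
\end{proof}

The added noise lives entirely where the two registers disagree. Alice and Bob will thus be able to locate it at little cost, before it can damage their ebit.

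\subsection{Assembling}

Alice has further registers $X,P_A,Y_A$ and Bob has $P_B,Y_B$, each with basis $\cV$. For $x,y\in\cV$, let
\begin{align}
\ket{\phi_{x,y}}=\bigotimes_{l=1}^2\frac1{\sqrt q}\sum_{a\in\mathbb Z_q}e^{2\pi\mathrm i(x_la^2+y_la)/q}\ket a ,
\end{align}
and let $W_x$ be the unitary $\ket y\mapsto\ket{\phi_{x,y}}$ on $Y_B$. These are products of the mutually unbiased bases of \cite{WF89}. For tuples $x,y\in\cV^n$ and every state $\beta$ on $Y_B^n$,
\begin{align}\label{eq:design}
\sum_{x,y\in\cV^n}\bra{\phi_{x,y}}\beta\ket{\phi_{x,y}}^2\leq4^n .
\end{align}
To see this, sum $\phi_{x,y}^{\otimes2}$ for a single qudit. The entry $\ket{a_1,a_2}\bra{a_3,a_4}$ survives, with coefficient one, exactly when the two pairs have equal sums and equal sums of squares. As $q$ is odd, this means that they agree up to order. The sum is therefore at most $I+\mathrm{SWAP}$. Taking the product over $2n$ qudits bounds the left side of \eqref{eq:design} by a sum of $4^n$ purities of marginals of $\beta$.

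First, apply Lemma~\ref{lem:hide} to $Y_AY_B$, and denote the resulting objects by $S_1,J_1,\nu_1,\cH_1$. With $\ket\Psi=q^{-1}\sum_y\ket{y,y}$, the state $\gamma=\cH_1(\Psi)$ is PPT, and
\begin{align}\label{eq:gamma}
0\leq\gamma^\Gamma\leq\bar\Psi\otimes\pi+2I\otimes J_1 .
\end{align}

Next, let $m=\lceil2^{\sqrt L}\rceil<q$. For $r\in\{1,\dots,m\}$ and $a\in\cV$, let $\ell_r(a)=a_1+ra_2$. Any two of these linear forms determine $a$. Take independent uniform random variables $z\in\{1,\dots,6\}$, $r\in\{1,\dots,m\}$ and $x,p,y\in\cV$, and define
\begin{gather}
w=x+zp,\qquad s=\ell_r(p),\qquad v=\ell_r(x),\\
e=(z,w,r,s),\qquad g=(r,s,v),\qquad u=(x,p,y).
\end{gather}
Eve will be able to learn $e$. The variable $g$ is a function of $e$, since $v=\ell_r(w)-zs$, and $z$ is independent of $(g,u)$. With $W=\sum_x\proj x_X\otimes W_x$, put
\begin{align}
\ket{\theta^e}=\frac1{\sqrt q}\sum_{p:\,\ell_r(p)=s}\ket{w-zp}_X\ket p_{P_A}\ket p_{P_B},\qquad\tau^e=W(\theta^e\otimes\gamma)W^\dagger .
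\end{align}

Finally, apply Lemma~\ref{lem:hide} to all the systems introduced so far, with $P_A$ and $P_B$ distinguished. This gives $S_2,J_2,\nu_2,\cH_2$, and from now on $\Pi_{\neq}$ refers to this second application. Our state is
\begin{align}
\rho=\EE\,\rho^e,\qquad\rho^e=\cH_2(\psi_z\otimes\tau^e).
\end{align}
We choose first $J_1$ and then $J_2$ so small that $\nu_1,\nu_2\leq1/q$ and that
\[
J_0=2I\otimes J_1\otimes\pi_{S_2}+2\,\Pi_{\neq}\otimes J_2
\]
is $1$-small. Here $I$ acts on all registers other than $S_1$ and $S_2$.

We need three properties of this construction. Dephasing $\tau^e$ in $p$ gives
\[
\bar\tau^e=\EE\big[\proj{x,p,p}\otimes W_x\gamma W_x^\dagger\,\big|\,e\big].
\]
Hence $\bar\tau^g:=\EE[\bar\tau^e|z,g]$ is PPT and does not depend on $z$. The map $\cH_2$ is affine, and $\bar\psi\otimes\bar\tau^g$ is PPT. By Lemma~\ref{lem:hide},
\begin{align}\label{eq:ppt}
\rho^g:=\EE[\rho^e|g]\ \text{ is PPT for every }g .
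\end{align}
In particular, $\rho$ is PPT. For $\rho^{z,g}:=\EE[\rho^e|z,g]$, the same lemma gives
\begin{align}\label{eq:zg}
(\rho^{z,g})^\Gamma\leq\frac{(\psi_z\otimes\bar\tau^g\otimes\pi)^\Gamma}{1+\nu_2}+2\,\Pi_{\neq}\otimes J_2 .
\end{align}
Lastly, define the product states
\[
\sigma^u=\proj{x,p,y}_{XP_AY_A}\otimes\proj p_{P_B}\otimes(\phi_{x,y})_{Y_B}\otimes\pi_{C_AC_BS_1S_2}.
\]
Combining \eqref{eq:hide} and \eqref{eq:gamma} with $\pm\psi_z^\Gamma\leq I=18\pi$ yields
\begin{align}\label{eq:dom}
\pm(\rho^e)^\Gamma\leq18\,\EE[\sigma^u|e]+J_0 .
\end{align}

\subsection{Distilling}

Consider the following procedure on one copy. Alice measures $X,P_A,Y_A$ and obtains $x,p,y$. Bob measures $P_B$ and obtains $p'$. If $p'\neq p$, the copy is rejected, the public record is $M=\perp$, and Bob sets $y'=0$. If $p'=p$, then $C_AC_B$ is supported on the span of the $\ket{\psi_z}$. The parties then measure $z$ by Lemma~\ref{lem:erase}(i) and recover their ebit. Alice announces $w=x+zp$, so the public record is $M=(z,w)$. Bob computes $x$, applies $W_x^\dagger$ to $Y_B$, and measures it to obtain $y'$. The raw keys are $R_A=(p,y)$ and $R_B=(p',y')$.

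On $n$ copies, the comparison of $p$ with $p'$ is done by hashing. Alice announces a random hash of $p^n$ of length $nH(p|p')+o(n)$. Bob recovers $p^n$ with vanishing error \cite{SW73} and tells her which copies to reject. The accepted copies are then processed in turn with the same ebit. A second hash, of length $nH(R_A|R_B)+o(n)$, gives Bob $R_A^n$.

Up to vanishing error, the result is $n$ independent copies of $R_AME$, together with the two hashes and independent random bits. If $b$ further bits are disclosed about such an i.i.d.\ source, privacy amplification extracts $nH(R_A|ME)-b-o(n)$ secret bits with vanishing error \cite{R05}. Every rate below
\begin{align}\label{eq:rate}
H(R_A|ME)-H(R_A|R_B)-H(p|p')
\end{align}
is therefore achieved.

We first evaluate \eqref{eq:rate} for the state $\rho^\circ$ obtained by setting $J_1=J_2=0$. It is purified by the uniform superposition, over $(z,r,x,p,y)$, of the vectors
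\[
\ket{\psi_z}\ket{x,p,p}\ket y\ket{\phi_{x,y}}\otimes(V_y\otimes V_p\otimes I)\ket\pi_{S_1S_2\hat S}\otimes\ket{z,\,x+zp,\,r,\,\ell_r(p)} .
\]
Here $\ket\pi$ purifies the maximally mixed state of $S_1S_2$, and Eve holds $\hat S$ and the last factor. In this case $R_B=R_A$, and $R_A$ is uniform on $\cV^2$ and independent of $M$. Given $R_A$ and $M$, Eve holds $\ket{z,w}$, a maximally mixed $\hat S$, and a pure state of the register $(r,s)$, which has dimension $mq$. So \eqref{eq:rate} is at least $4L-\log(mq)=3L-\log m$.

Since $\rho\geq(1-2/q)\rho^\circ$, the two states have purifications within trace distance $\eta=\sqrt{2/q}$. The single-copy procedure is a fixed measurement, once $\{\psi_z\}$ is completed arbitrarily. By \cite{W16}, each term of \eqref{eq:rate} then changes by at most $2\eta\log q^4+(1+\eta)h(\frac\eta{1+\eta})$, where $h$ is the binary entropy. This tends to zero as $q$ grows, and (b) follows.

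\subsection{Lifting}

Fix a protocol on $\rho^{\otimes n}$ with error $\epsilon$ that uses no ebit. Put $k=\log|\cK|$ and
\begin{align}
\Delta=3nL-(1-2\epsilon)k .
\end{align}
We will show that $\Delta\geq nL/30000$, which implies (a). From here on, letters such as $z,x,e$ denote $n$-tuples, and subscripts index the copies.

The outcome $t=(f,\kappa_A,\kappa_B)$ of the protocol corresponds to a measurement operator of the form $M_t=\alpha_{f,\kappa_A}\otimes\beta_{f,\kappa_B}$. Since Eve holds a purification, she can perform a measurement whose outcome $e$ has the joint law
\[
\PP(e,t)=\PP(e)\tr\Big[M_t\bigotimes_j\rho^{e_j}\Big].
\]
The bound of \cite{AS20} shows that total variation distance $\epsilon$ changes a conditional entropy of $K_B$ by at most $\epsilon k+1$. Comparing with an ideal key gives
\begin{align}\label{eq:secure}
H(K_B|F,e)\geq(1-\epsilon)k-1,\qquad H(K_B|K_A)\leq\epsilon k+1 .
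\end{align}

The variable $u$ does not exist in this experiment, because $\rho^e$ is coherent in $u$. We now adjoin it. Write $J_0=\sum_{\xi\neq0}\lambda_\xi\omega_\xi$ with $\sum_{\xi\neq0}\lambda_\xi^{3/4}\leq1$. Put $\lambda_0=18$ and $\Lambda=\sum_\xi\lambda_\xi\leq19$. Let $\sigma^{u,0}=\sigma^u$, and let $\sigma^{u,\xi}=\omega_\xi$ for $\xi\neq0$. Define a law $\QQ$ under which $z,r,u,\xi$ are independent, the first three are uniform, the $\xi_j$ are i.i.d.\ with probabilities $\lambda_\xi/\Lambda$, and
\[
\QQ(t|z,r,u,\xi)=\tr\Big[M_t^\Gamma\bigotimes_j\sigma^{u_j,\xi_j}\Big].
\]
This is a probability law because the $M_t^\Gamma$ form a measurement. The trace in $\PP(e,t)$ is unchanged if both factors are partially transposed. So \eqref{eq:dom} gives $\PP(e,t)\leq\Lambda^n\QQ(e,t)$.

Extend $\PP$ to all the variables by setting $\PP(\cdot|e,t)=\QQ(\cdot|e,t)$. Then $\PP\leq\Lambda^n\QQ$ pointwise, and in particular $\PP(\xi)\leq\prod_j\lambda_{\xi_j}$. The Shannon entropy is at most the R\'enyi entropy of order $3/4$, so
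\begin{align}\label{eq:lift}
D(\PP\|\QQ)\leq5n,\qquad H(\xi)\leq4n\log(18^{3/4}+1)\leq14n .
\end{align}
All entropies and expectations below are taken under $\PP$.

\subsection{Estimating}

We show that when $\Delta$ is small, the transcript nearly determines $w$ and says little about $s$. Let $F'=(F,\xi)$.

We begin by limiting the key that can be drawn from $Y_B$. Define $\QQ^\circ$ like $\QQ$, but with each $\phi_{x_j,y_j}$ replaced by $\pi$. The states $\sigma^{u,\xi}$ are products, and Bob's factor depends on $(x,y)$ only through $\phi_{x,y}$. Hence
\[
\QQ(t|z,r,u,\xi)=a\,\bra{\phi_{x,y}}B\ket{\phi_{x,y}},\qquad\QQ^\circ(t|z,r,u,\xi)=a\,q^{-2n}\tr B .
\]
The number $a\geq0$ depends only on $(f,\kappa_A,u,\xi)$. The operator $B\geq0$ on $Y_B^n$ depends only on $(f,\kappa_B,p,\xi)$, and acts as the identity on copies with $\xi_j\neq0$. Under $\QQ^\circ$, therefore, $K_A$ and $K_B$ are independent given $(F',p)$. With $\hat B=B/\tr B$, it follows that
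\[
I(K_A;K_B|F',p)\leq D(\PP\|\QQ^\circ)=D(\PP\|\QQ)+2nL+\EE\log\bra{\phi_{x,y}}\hat B\ket{\phi_{x,y}} .
\]
Condition on $(F',K_B,p)$, which fixes $\hat B$. Gibbs' inequality and \eqref{eq:design} give
\[
2\,\EE\log\bra{\phi_{x,y}}\hat B\ket{\phi_{x,y}}\leq2n-H(x,y|F',K_B,p).
\]
Together with \eqref{eq:secure} and \eqref{eq:lift}, this yields
\begin{align}\label{eq:mub}
H(K_B|F',p)+\tfrac12H(x|F',K_B,p)\leq2nL+\epsilon k+O(n).
\end{align}

Next we use secrecy. Let $\mu=H(p|F',e)$. Given $e$, each $p_j$ lies on a line, so $\mu\leq nL$. Since $e$ and $p$ determine $x$,
\begin{align*}
(1-\epsilon)k-O(n)\leq H(K_B|F',e)&\leq\mu+H(K_B|F',p,x)\\
&=\mu+H(K_B|F',p)-I(K_B;x|F',p).
\end{align*}
Insert \eqref{eq:mub} and use $H(x|F',p)=H(x|F',K_B,p)+I(K_B;x|F',p)$. The result is
\begin{align}\label{eq:slack}
(nL-\mu)+\tfrac12H(x|F',p)\leq\Delta+O(n).
\end{align}

Now we use the fact that the protocol cannot know the direction $r$. Let $G=(F',z,w)$, so that $\mu=H(p|G,r,s)$. Let $r'$ be a conditionally independent copy of $r$ given $(p,G)$, and let $s'_j=\ell_{r'_j}(p_j)$. Let $n_0$ be the expected number of $j$ with $r_j=r'_j$. Under $\QQ$, the variable $r$ is uniform and independent of $(p,G)$. So \eqref{eq:lift} gives
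\[
n\log m-5n\leq H(r|p,G)\leq H(r|r')\leq n+(n-n_0)\log m ,
\]
and hence $n_0\leq6n/\sqrt L$. The values $(r,s,r',s')$ determine $p_j$ when $r_j\neq r'_j$, and confine it to a line otherwise. Therefore
\[
\mu=H(p|G,r',s')\leq H(r)+H(s|G,r)+n_0L=H(s|G,r)+O(n\sqrt L).
\]
By \eqref{eq:slack}, we obtain the first estimate we need:
\begin{align}\label{eq:s}
H(s|F,z,w,r)\geq H(s|G,r)\geq nL-\Delta-O(n\sqrt L).
\end{align}
We also have $H(p|G)\geq H(s|G,r)+\mu\geq2\mu-O(n\sqrt L)$. Using \eqref{eq:slack} once more gives the second estimate:
\begin{align}
H(w|F)&\leq H(\xi)+H(w|F',p)+I(w;p|F')\notag\\
&\leq H(x|F',p)+2nL-H(p|G)+O(n)\notag\\
&\leq2\Delta+O(n\sqrt L).\label{eq:w}
\end{align}
The left sides of \eqref{eq:s} and \eqref{eq:w} involve only $F$ and $e$. They are thus statements about the actual experiment, to which we now return.

\subsection{Guessing}

We construct a guess for $z_j$ from $F$ and $g$. Put
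\[
b_j=\ell_{r_j}(w_j)=v_j+z_js_j,\qquad T_j=(F,r,s_{<j},v_{<j}).
\]
Since $v_{<j}$ is a function of $(z,w,r,s_{<j})$, the chain rule gives
\begin{align}\label{eq:sj}
\sum_jH(s_j|T_j)\geq H(s|F,z,w,r).
\end{align}
Since $(T_j,z_{<j})$ determines $b_{<j}$, it also gives $\sum_jH(b_j|T_j,z_{<j})\leq H(b|F,r)\leq H(w|F)$. Removing $z_{<j}$ from the conditioning costs little:
\begin{align*}
\sum_jI(b_j;z_{<j}|T_j)&\leq\sum_j\big[H(s_j,v_j,z_j|T_j)-H(s_j,v_j,z_j|T_j,z_{<j})\big]\\
&\leq H(s,v|F,r)+n\log6-H(s,v,z|F,r)\leq n\log6 .
\end{align*}
Thus
\begin{align}\label{eq:bj}
\sum_jH(b_j|T_j)\leq H(w|F)+n\log6 .
\end{align}

Let $\cL_j$ be the set of values of $b_j$ that have conditional probability at least $q^{-1/4}$ given $T_j$. It has at most $q^{1/4}$ elements. Let $\hat z_j$ be the least $z'\in\{1,\dots,6\}$ with $v_j+z's_j\in\cL_j$, and let $\hat z_j=1$ if there is none. If $\hat z_j\neq z_j$, then either $b_j\notin\cL_j$, or $s_j$ lies in
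\[
\cS_j=\{(a-a')/i\ :\ a,a'\in\cL_j,\ 1\leq i\leq5\}\subseteq\mathbb Z_q .
\]
By Markov's inequality, $\PP(b_j\notin\cL_j)\leq4H(b_j|T_j)/L$. The set $\cS_j$ is determined by $T_j$ and has at most $5\sqrt q\leq q^{2/3}$ elements. So $H(s_j|T_j)\leq1+L-\frac L3\PP(s_j\in\cS_j)$. Summing over $j$ and using \eqref{eq:s}--\eqref{eq:bj}, we find
\begin{align}\label{eq:upper}
\sum_j\PP(\hat z_j\neq z_j)\leq\frac{11\Delta}{L}+O\Big(\frac n{\sqrt L}\Big).
\end{align}

On the other hand, no guess based on $F$ and $g$ can be very good. Fix $j$ and condition on $g$. Then $z_j$ is uniform, and $\hat z_j$ is a function of $F$. So $\hat z_j$ is the outcome of a measurement $\{\hat M_z\}$ with PPT elements. Given $z_j=z$, the measured state is $\rho^{z,g_j}\otimes\Omega$, where $\Omega=\bigotimes_{i\neq j}\rho^{g_i}$ is PPT by \eqref{eq:ppt}. Taking partial transposes and applying \eqref{eq:zg} gives
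\[
\PP(\hat z_j=z_j|g)\leq\frac16\sum_z\tr\big[\hat M_z(\psi_z\otimes\bar\tau^{g_j}\otimes\pi\otimes\Omega)\big]+2\nu_2 .
\]
The ancilla $\bar\tau^{g_j}\otimes\pi\otimes\Omega$ is PPT and does not depend on $z$. Absorbing it into the measurement leaves a measurement on $C_AC_B$ whose elements are still PPT. Lemma~\ref{lem:erase}(ii) now shows that
\begin{align}\label{eq:lower}
\PP(\hat z_j\neq z_j)\geq\frac1{2600}-\frac2q .
\end{align}
Comparing \eqref{eq:upper} with \eqref{eq:lower} gives $\Delta\geq nL\big(\frac1{28600}-O(L^{-1/2})\big)$. For large $q$ this is at least $nL/30000$, uniformly in $n$ and in the protocol. This proves (a).

\subsection{Perturbing}

Enlarge each party's space by two dimensions, and place an ebit in the new block. For $0\leq\eta<1$, let
\begin{align}
\rho_\eta=(1-\eta)\,\rho\oplus\eta\,\Phi .
\end{align}
The dimension does not depend on $\eta$, and $\rho_\eta\to\rho_0$ as $\eta\to0$. If $\eta>0$, local measurements of the block turn $n$ copies of $\rho_\eta$ into $(1-\eta)n-o(n)$ copies of $\rho$ and at least one ebit, with probability tending to one. Hence
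\begin{align}
\liminf_{\eta\downarrow0}K_D(\rho_\eta)\geq3L-2\sqrt L,\qquad\text{whereas}\qquad K_D(\rho_0)\leq3L-L/30000 .
\end{align}

To see that the strong converse fails, run the protocol of (b) with $\ket{00}$ in place of the ebit. These two states are at trace distance $1/\sqrt2$. The resulting protocol uses only $\rho^{\otimes n}$, has rate $3L-2\sqrt L$, and has error at most $1/\sqrt2+o(1)$.

For channels we use teleportation, as in \cite{BDSW96}. Given a state $\sigma_{AB}$, let $\cN_\sigma$ perform a Bell measurement on its input and the $A$ share of $\sigma$, and output $B$ together with the outcome. One copy of $\sigma$ and public communication simulate one use of $\cN_\sigma$, with Eve holding its environment. Conversely, Alice can send half of a maximally entangled state through $\cN_\sigma$. Bob announces the outcome, she applies the Pauli correction, and they share $\sigma$. Thus $P_\leftrightarrow(\cN_\sigma)=K_D(\sigma)$, and every protocol for $\sigma$ gives one for $\cN_\sigma$ with the same rate and error. Also $\|\cN_\sigma-\cN_{\sigma'}\|_\diamond\leq\|\sigma-\sigma'\|_1$. Both conclusions therefore hold for the channels $\cN_{\rho_\eta}$, and the Main Result is proved.

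\section{Concluding remarks}

Although the entropies that describe secret key obey tight continuity bounds, the key rate itself admits no modulus of continuity, even one that depends on the dimension. It follows that $K_D$ is not an infimum of continuous functions. Every continuous upper bound on $K_D$, such as the regularized relative entropy of entanglement or the squashed entanglement, exceeds it at $\rho_0$ by at least $L/30000-2\sqrt L$. Part (b) also shows that a catalyst can raise the asymptotic key rate of a PPT state, although no catalyst makes such a state yield ebits \cite{LRS23}.

We made no attempt to optimize the constants, and the dimension of $\rho$ is very large. The protocol in (b) relies on the kernel of $\rho$, since noise that cannot be located would destroy the ebit. We do not know whether $K_D$ is continuous at all states of full rank. The argument also leaves open the strong converse for two-way entanglement distillation, where the parties can manufacture the missing ebit whenever the rate is positive.

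\begin{thebibliography}{99}
\bibitem{AS20} M.~A. Alhejji and G.~Smith, ``A tight uniform continuity bound for equivocation,'' in \emph{Proc. IEEE ISIT}, 2020.
\bibitem{BCKLZ26} M.~Berta, P.~Costa Rico, G.~Kossmann, L.~Lami, and J.~A. Zeiss, ``Sharp continuity of quantum conditional entropy,'' arXiv:2607.24687, 2026.
\bibitem{AF04} R.~Alicki and M.~Fannes, ``Continuity of quantum conditional information,'' \emph{J. Phys. A}, vol.~37, p.~L55, 2004.
\bibitem{W16} A.~Winter, ``Tight uniform continuity bounds for quantum entropies,'' \emph{Commun. Math. Phys.}, vol.~347, pp.~291--313, 2016.
\bibitem{LS09} D.~Leung and G.~Smith, ``Continuity of quantum channel capacities,'' \emph{Commun. Math. Phys.}, vol.~292, pp.~201--215, 2009.
\bibitem{SS26} L.~Schmitt and D.~Sutter, ``Distillable entanglement is continuous,'' arXiv:2610.35722, 2026.
\bibitem{SW26} V.~Singh and M.~M. Wilde, ``Two-way assisted quantum and secret-key capacities from bipartite state distillation,'' arXiv:2612.25102, 2026.
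\bibitem{DBH26} S.~Das, S.~B\"auml, and K.~Horodecki, ``The composition of any two PPT channels is key breaking,'' arXiv:2612.02372, 2026.
\bibitem{DW05} I.~Devetak and A.~Winter, ``Distillation of secret key and entanglement from quantum states,'' \emph{Proc. R. Soc. A}, vol.~461, pp.~207--235, 2005.
\bibitem{HHHO09} K.~Horodecki, M.~Horodecki, P.~Horodecki, and J.~Oppenheim, ``General paradigm for distilling classical key from quantum states,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, pp.~1898--1929, 2009.
\bibitem{HHHO05} K.~Horodecki, M.~Horodecki, P.~Horodecki, and J.~Oppenheim, ``Secure key from bound entanglement,'' \emph{Phys. Rev. Lett.}, vol.~94, 160502, 2005.
\bibitem{CHT26} H.-C. Cheng, C.~Hirche, and M.~Tomamichel, ``The exact strong converse exponent for private communication over quantum channels,'' arXiv:2609.38144, 2026.
\bibitem{BT26} S.~Beigi and M.~Tomamichel, ``Strong converses for quantum channel capacities from blowing-up lemmata,'' arXiv:2609.11771, 2026.
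\bibitem{GKS23} R.~Ganardi, T.~V. Kondra, and A.~Streltsov, ``Catalytic and asymptotic equivalence for quantum entanglement,'' arXiv:2305.03488, 2023.
\bibitem{LRS23} L.~Lami, B.~Regula, and A.~Streltsov, ``No-go theorem for entanglement distillation using catalysis,'' arXiv:2305.03489, 2023.
\bibitem{YDY12} N.~Yu, R.~Duan, and M.~Ying, ``Four locally indistinguishable ququad-ququad orthogonal maximally entangled states,'' \emph{Phys. Rev. Lett.}, vol.~109, 020506, 2012.
\bibitem{HM11} U.~Haagerup and M.~Musat, ``Factorization and dilation problems for completely positive maps on von Neumann algebras,'' \emph{Commun. Math. Phys.}, vol.~303, pp.~555--594, 2011.
\bibitem{HPHH08} K.~Horodecki, \L.~Pankowski, M.~Horodecki, and P.~Horodecki, ``Low-dimensional bound entanglement with one-way distillable cryptographic key,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, pp.~2621--2625, 2008.
\bibitem{BCHW15} S.~B\"auml, M.~Christandl, K.~Horodecki, and A.~Winter, ``Limitations on quantum key repeaters,'' \emph{Nat. Commun.}, vol.~6, 6908, 2015.
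\bibitem{WF89} W.~K. Wootters and B.~D. Fields, ``Optimal state-determination by mutually unbiased measurements,'' \emph{Ann. Phys.}, vol.~191, pp.~363--381, 1989.
\bibitem{SW73} D.~Slepian and J.~K. Wolf, ``Noiseless coding of correlated information sources,'' \emph{IEEE Trans. Inf. Theory}, vol.~19, pp.~471--480, 1973.
\bibitem{R05} R.~Renner, ``Security of quantum key distribution,'' Ph.D. dissertation, ETH Z\"urich, 2005, arXiv:quant-ph/0512258.
\bibitem{BDSW96} C.~H. Bennett, D.~P. DiVincenzo, J.~A. Smolin, and W.~K. Wootters, ``Mixed-state entanglement and quantum error correction,'' \emph{Phys. Rev. A}, vol.~54, pp.~3824--3851, 1996.
\end{thebibliography}

\end{document}
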